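# The KPZ Equation for Planar Random Walks in Random Environments under (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exit law on a line at distance $n$ of a random walk in a static, elliptic, i.i.d. environment on $\mathbb Z^2$ satisfying Sznitman's condition (T). Its quenched mean has Gaussian fluctuations of exact order $n^{1/4}$, unless the local drift is confined to a line. For moderate deviations smaller than $n^{3/4}$, quenched and annealed tail probabilities are equivalent. At the scale $n^{3/4}$, their ratio converges to the normalized exponential of the narrow-wedge solution of the KPZ equation. In the large deviation regime, the gap between the annealed and quenched logarithmic moment generating functions is quartic at the origin, with the KPZ constant $1/24$. We need neither weak disorder, nor uniform ellipticity, nor any moment of the regeneration time.

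## 1 Introduction

A quenched central limit theorem says that, at the diffusive scale, a typical environment cannot be told from the averaged one. This paper determines, for planar walks under (T), how large the difference is and at which scale it takes over. We define the model, recall what is known, and then state the results.

### 1.1 Model

Under $\mathbb P$, let $(\omega_x)_{x\in\mathbb Z^2}$ be i.i.d. probability vectors on the four unit vectors, with $\omega_x(e)>0$ almost surely. The walk $X$ jumps from $x$ to $x+e$ with probability $\omega_x(e)$. Its quenched law from $x$ is $P_{x,\omega}$, and its annealed law is $\mathbb P_x$. The local drift at $x$ is $\sum_e\omega_x(e)e$.

We call $C_n=\{x:x_1=n\}$ the $n$-th *column*. Let $H_n$ be its hitting time and $Y_n=X_{H_n}\cdot e_2$. The *regeneration times* $\tau_1<\tau_2<\cdots$ are those times $H_n$, with $n>X_0\cdot e_1$, after which the walk never goes to the left of $C_n$. We assume throughout the following condition of Sznitman [18].

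**Condition (T).** The walk is transient in direction $e_1$, and $\mathbb E_0\exp(c\sup_{t\le\tau_1}|X_t|)<\infty$ for some $c>0$.

Condition (T) in any direction implies it in a coordinate direction [9, Theorem 2.4], so the choice of $e_1$ is harmless.

For complex $\zeta$ near $0$, define the analytic function $\Lambda$, with $\Lambda(0)=0$, by
$$\mathbb E_0\,\mathcal E_\zeta(X_{\tau_2}-X_{\tau_1})=1,\qquad \mathcal E_\zeta(x)=e^{\zeta x_2-\Lambda(\zeta)x_1}.$$
For small real $\lambda$, renewal theory gives $\Lambda(\lambda)=\lim n^{-1}\log\mathbb E_0e^{\lambda Y_n}$. Put $\rho=\Lambda'(0)$ and $\sigma^2=\Lambda''(0)$. Ellipticity implies $\sigma>0$.

### 1.2 Motivation

Quenched invariance principles for ballistic walks were obtained by Berger and Zeitouni [7] and by Rassoul-Agha and Seppäläinen [17] under high moments of $\tau_1$. Bouchet, Sabot and dos Santos [8] needed barely more than a second moment, given a stretched-exponential form of (T). These proofs bound the variance of quenched expectations from above by the number of intersections of two walks. They leave three questions open.

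1. What is the true size of the fluctuations of the quenched mean? This is asked in [16].
2. How far into the tails do the quenched and annealed laws agree?
3. By how much do their large deviations differ? For $d\ge4$, Yilmaz [21] proved equality of the rate functions on an open set adjacent to the velocity. For $d=2,3$, Yilmaz and Zeitouni [22] found classes of environments in which they differ.

Much more is known when the environment is resampled at every time step. The quenched mean then fluctuates on the scale $n^{1/4}$ [4], and the Beta walk is exactly solvable [5]; see [6] for higher dimensions. A KPZ regime at distance $n^{3/4}$ was predicted by Le Doussal and Thiery [12] and established by Das, Drillick and Parekh [10] and by Parekh [15]. These results use the independence of successive transition kernels, which fails in a static environment because the walk backtracks. To our knowledge, no KPZ limit was previously known for walks that can backtrack in a static environment.

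### 1.3 Main results

**Theorem 1.1 (Quenched mean).** *There is $\gamma\in[0,\infty)$ such that, under $\mathbb P$,*
$$n^{-1/4}\big(E_{0,\omega}Y_n-\rho n\big)\ \Rightarrow\ \mathcal N\Big(0,\frac{\gamma^2}{\sigma\sqrt\pi}\Big),$$
*with convergence of variances. Moreover, $\gamma=0$ if and only if the local drift lies almost surely in a fixed line through the origin.*

Let $\mathcal Z_b(s,a;t,a')$ be the fundamental solution of the Itô equation
$$\partial_t\mathcal Z=\tfrac{\sigma^2}{2}\,\partial_a^2\mathcal Z+b\,\mathcal Z\,\xi ,$$
where $\xi$ is space-time white noise. Its logarithm is the narrow-wedge solution of the KPZ equation. We write $\mathcal S$ for the standard case $\sigma=b=1$.

**Theorem 1.2 (KPZ limit).** *Let $\lambda=\lambda_N>0$ satisfy $N^{1/4}\lambda\to\beta\in[0,\infty)$ and $N^{1/2}\lambda\to\infty$. For $t>0$ and $a\in\mathbb R$, put $n=\lfloor Nt\rfloor$ and $y=\lfloor n\Lambda'(\lambda)+a\sqrt N\rfloor$. Then*$$\sqrt N\,\lambda\,e^{\lambda y-n\Lambda(\lambda)}\,P_{0,\omega}(Y_n\ge y)\ \Rightarrow\ \mathcal Z_{\beta\gamma}(0,0;t,a),$$
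*jointly for finitely many $(t,a)$, and with convergence of means.*

**Corollary 1.3.** *Let $y_n=\rho n+u_nn^{3/4}$ with $n^{1/4}u_n\to\infty$. Put*
$$\mathcal R_n=\frac{P_{0,\omega}(Y_n\ge y_n)}{\mathbb P_0(Y_n\ge y_n)},\qquad T_n=\frac{\gamma^4u_n^4}{\sigma^{10}}.$$

1. *If $u_n\to0$, then $\mathcal R_n\to1$ in probability.*
2. *If $T_n\to T\in(0,\infty)$, then $\mathcal R_n\Rightarrow\sqrt{2\pi T}\,\mathcal S(0,0;T,0)$.*
3. *If $\gamma>0$, there is $u_n^*\to\infty$ such that, whenever $u_n\to\infty$ and $u_n\le u_n^*$, the variable $(\log\mathcal R_n+T_n/24)/(T_n/2)^{1/3}$ converges to the GUE Tracy–Widom law.*

In the last theorem, $\lambda$ is kept fixed while $n\to\infty$.

**Theorem 1.4 (Large deviation gap).** *Suppose $\gamma>0$. The lower and upper limits, as $n\to\infty$, of $n^{-1}\log E_{0,\omega}e^{\lambda Y_n}$ are almost surely constant. As $\lambda\to0$, both equal*
$$\Lambda(\lambda)-\frac{\gamma^4}{24\,\sigma^2}\,\lambda^4+o(\lambda^4).$$

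**Remark 1.1.** The results concern exit laws. We do not treat the position at a fixed time, which is also affected by traps. The sequence $u_n^*$ is not explicit.

The proofs borrow the martingale decomposition over the environment from [7, 8], and the joint regenerations of two walks from [17, 8]. The chaos expansion follows Alberts, Khanin and Quastel [1]. Theorem 1.4 is the analogue of Nakashima's theorem [14] for directed polymers. Two steps are new:

- A Liouville lemma for the pair of walks shows that the tilted exit law is locally proportional, in mean square, to an invariant density.
- A Fourier estimate then closes a second moment bound without logarithmic loss. It turns the martingale decomposition into a discrete stochastic heat equation with local noise.

### 1.4 Outline

Section 2 gives an example. Section 3 deduces the limit theorems from two auxiliary theorems, which are proved in Sections 4 and 5. Section 6 characterizes the vanishing of $\gamma$, and Section 7 proves Theorem 1.4.

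## 2 An illustration: Dirichlet environments

Let $\omega_0$ have the Dirichlet law with weights $\alpha_1,\dots,\alpha_4$ attached to $e_1,e_2,-e_1,-e_2$. This environment is not uniformly elliptic. If $|\alpha_1-\alpha_3|+|\alpha_2-\alpha_4|>1$, then (T) holds; see [20] and [8, Section 2]. The law has full support, so $\gamma>0$, and all our results apply after a lattice symmetry.

The quenched central limit theorem of [8] requires in addition
$$\kappa:=2\sum_i\alpha_i-\max(\alpha_1+\alpha_3,\alpha_2+\alpha_4)>2 .$$
No such restriction appears here. For instance, the weights $(1.2,\,0.05,\,0.05,\,0.05)$ are covered, although $\kappa=1.45$.

## 3 Proof of the limit theorems

Constants $c,C$ may depend on $\mathbb P$ and $\beta$. The number $\delta_0>0$ is small and fixed, and $|\cdot|$ is the sup norm. We write $\mathcal F_n=\sigma(\omega_x:x_1<n)$. The translate of a random variable $F=F(0)$ to the site $x$ is $F(x)$.

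### 3.1 Cuts and a corrector

A path *to $C_n$* ends at its first visit to $C_n$. Its *weight* is the product of the transition probabilities along it. A column $m$ is a *cut* of a path if the path never goes to the left of $C_m$ after first visiting it. The weights of the portions before and after a cut depend on disjoint sets of columns, so they are independent.

For $u_1\le x_1$, let $K(u,x)=P_{u,\omega}(X_{H_{x_1}}=x)$, and let $K(u,x)=0$ otherwise. This variable is $\mathcal F_{x_1}$-measurable.

The slabs of the walk between regeneration times are independent, and identically distributed apart from the first [19]. Hence (T) gives
$$\mathbb P_0\Big(\sup_{t\le\tau_j}|X_t|>r\Big)\le Ce^{-cr}\qquad(r\ge Cj).\tag{3.1}$$

**Lemma 3.1.** *For real $|\lambda|\le2\delta_0$, give each path from $0$ to $C_n$ the mass $\mathbb E[\text{weight}]\,\mathcal E_\lambda(\text{endpoint})$. Then:*

1. *The total mass is at most $C$.*
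2. *The paths leaving the strip $|x_2-\Lambda'(\lambda)x_1|\le r$ have mass at most $C\exp(-c\min(r^2/n,r))$.*
3. *The paths that reach $C_{-L}$, or have no cut among $L$ prescribed consecutive columns of $[1,n)$, have mass at most $Ce^{-cL}$.*

*Proof.* The mass factorizes when the path is split at its cuts in $[1,n)$. For each piece but the first, it is the law of a slab multiplied by $\mathcal E_\lambda$. By the definition of $\Lambda$, this is a probability under which $x_2-\Lambda'(\lambda)x_1$ has centered increment. For the first piece, the mass is at most $C\mathcal E_\lambda$ times the law of the first slab. All diameters have uniform exponential moments. The claims are therefore the usual bounds for sums of at most $n$ independent variables and for the gaps of a renewal process. ∎

Order the sites lexicographically and put
$$\partial_vF=\mathbb E[F\mid\omega_u,u\le v]-\mathbb E[F\mid\omega_u,u<v].$$
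A field $G$ with $G(v)=\partial_vG(v)$ for all $v$ is a *martingale difference field*. Its values are orthogonal.

Call $F$ *quasi-local of size $A$* if $F=\sum_{k\ge1}F_k$, where $F_k$ depends only on $\omega$ in $[-k,k]^2$ and $\|F_k\|_4\le Ae^{-c_0k}$. The constant $c_0>0$ is fixed in the next proof. Conditioning on any set of sites preserves this property. Define
$$\Psi_\zeta(x)=E_{x,\omega}\,\mathcal E_\zeta(X_{\tau_1}-x),\qquad M_n^\zeta(x)=\sum_{u\in C_n}K(x,u)\,\mathcal E_\zeta(u)\,\mathbb E[\Psi_\zeta(u)\mid\mathcal F_n].$$

**Lemma 3.2.** *We have $\Psi_\zeta=1+\sum_{j\ge1}\zeta^j\Psi^{(j)}$, where $\Psi^{(j)}$ is quasi-local of size $C^j$ and $\partial_v\Psi^{(j)}$ is quasi-local of size $C^je^{-c_0|v|}$. For $n\ge x_1$,*
$$M_{n+1}^\zeta(x)-M_n^\zeta(x)=\sum_{v\in C_n}\sum_{u\in C_n}K(x,u)\,\mathcal E_\zeta(u)\,\partial_v\Psi_\zeta(u).\tag{3.2}$$

*Proof.* Stop the walk on leaving $[-k,k]^2$. Let $X^{(k)}$ be the point where the stopped path enters its first cut among the positive columns, or $0$ if there is none. If $\sup_{t\le\tau_1}|X_t|<k$, then $X^{(k)}=X_{\tau_1}$. By (T) and Jensen's inequality, there is $c_0>0$ such that
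$$\|\Psi_\zeta(0)-E_{0,\omega}\mathcal E_\zeta(X^{(k)})\|_4\le Ce^{-2c_0k},$$
uniformly in a complex disc. Cauchy's estimates give the first claims, since $\partial_v$ annihilates functions of $\omega$ in $[-k,k]^2$ when $k<|v|$.

Let $\tau^n$ be the first regeneration time in a column larger than $n$. Then $M_n^\zeta(x)=\mathbb E[E_{x,\omega}\mathcal E_\zeta(X_{\tau^n})\mid\mathcal F_n]$. The times $\tau^{n+1}$ and $\tau^n$ differ only if $n+1$ is a cut. In that case they are separated by a slab that is independent of $\mathcal F_{n+1}$, and on which $\mathcal E_\zeta$ has mean one. Thus $M_{n+1}^\zeta(x)=\mathbb E[E_{x,\omega}\mathcal E_\zeta(X_{\tau^n})\mid\mathcal F_{n+1}]$, which gives (3.2). ∎

Put $\psi=\Psi^{(1)}$ and $\ell(x)=x_2-\rho x_1$. Differentiating at $\zeta=0$, we see that $\phi_n(x)=\mathbb E[E_{x,\omega}\ell(X_{\tau^n})\mid\mathcal F_n]$ satisfies
$$\phi_{n+1}(x)-\phi_n(x)=\sum_{v\in C_n}\sum_{u\in C_n}K(x,u)\,\partial_v\psi(u).\tag{3.3}$$

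We shall also use $\mathfrak b=P_{0,\omega}(X\text{ never reaches }C_{-1})$. It is quasi-local by the same argument. By ellipticity, $\{\mathfrak b>0\}$ is invariant under vertical shifts, so $\mathfrak b>0$ almost surely.

### 3.2 Two auxiliary theorems

Let $\lambda=\lambda_N\ge0$ with $N^{1/4}\lambda\to\beta$. For a large constant $z$, put
$$w(n)=\exp\big(-zn/N-N^{-1/4}(n-N)_+\big),\qquad \|G\|_w^2=\sum_{x_1\ge0}w(x_1)\,\mathbb E|G(x)|^2 .$$
For large $N$ and all $n,j\ge0$,
$$e^{-2jN^{-1/4}}\le w(n+j)/w(n)\le e^{-zj/N}.\tag{3.4}$$

The letter $U$ stands for either of the fields
$$Z(x)=K(0,x)\,\mathcal E_\lambda(x),\qquad Z^\nabla(x)=K(e_2,x)-K(0,x),$$
the second being used only with $\lambda=0$. Jensen's inequality and Lemma 3.1 give $\sum_{x\in C_n}\mathbb EU(x)^2\le Ce^{C\lambda^2n}$. Hence $\|U\|_w<\infty$.

**Theorem 3.3 (Local equilibrium).** *There is a stationary field $\mu>0$ such that $\mu(0)$ is $\mathcal F_0$-measurable, square integrable and of mean one, and*
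$$\mu(x)=\sum_{u\in C_m}\mu(u)K(u,x)\qquad(m<x_1).\tag{3.5}$$
*It has the following properties.*

1. *If $F$ is quasi-local of size $A$, then $\|UF\|_w\le CA(1+\|U\|_w)$ and $\|\mu(0)F\|_2\le CA$.*
2. *Along any subsequence on which $\|U\|_w\to\infty$, for all sites $v,v'$ and bounded local $F$,*
$$\frac1{\|U\|_w^2}\sum_{x_1\ge0}w(x_1)\,\mathbb E[U(x+v)U(x+v')F(x)]\ \longrightarrow\ \frac{\mathbb E[\mu(v)\mu(v')F]}{\mathbb E\mu(0)^2}.$$

Define the martingale difference fields
$$\Delta(v)=\sum_{u\in C_{v_1}}Z(u)\,\partial_v\psi(u),\qquad \Theta(v)=\sum_{u\in C_{v_1}}\mu(u)\,\partial_v\psi(u),$$
and the constant
$$\gamma=\|\Theta(0)\|_2 .$$
It is finite by Lemma 3.2 and Theorem 3.3(1).

Given $\varepsilon\in(0,1)$, choose a bounded variable $\eta=\partial_0\eta$, depending only on $\omega$ in some box $[-k,k]^2$, with $\|\Theta(0)-\eta\|_2\le\varepsilon$. This is possible because $\partial_0$ is an orthogonal projection.

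For $|\theta|\le\delta_0$, put $r(\theta)=e^{\Lambda(\lambda+i\theta)-\Lambda(\lambda)}$, so that $|r(\theta)|\le e^{-c\theta^2}$. Let
$$p(x)=\frac{\mathbf 1_{\{x_1\ge1\}}}{2\pi}\int_{-\delta_0}^{\delta_0}r(\theta)^{x_1}e^{-i\theta x_2}\,d\theta .$$
With the convention $x^0=u$, define
$$\Xi(u,x)=\sum_{j\ge0}\lambda^j\sum_{x^1,\dots,x^j}\ \prod_{i=1}^j\big[p(x^i-x^{i-1}-ke_1)\,\eta(x^i)\big]\ p(x-x^j).\tag{3.6}$$
Thus $\Xi=\Xi(0,\cdot)$ solves $\Xi=p+\lambda\,p*(\eta\,\Xi(\cdot-ke_1))$.

For $\lambda>0$, let $\varphi(j)=(1-e^{-\lambda})e^{-\lambda j}$ for $j\ge0$, and
$$V(u,x)=\sum_{j\ge0}\varphi(j)\,K(u,x+je_2)\,\mathcal E_\lambda(x+je_2-u).$$
Then $V(u,x)=(1-e^{-\lambda})\,\mathcal E_\lambda(x-u)\,P_{u,\omega}(Y_{x_1}\ge x_2)$.

**Theorem 3.4 (Discrete heat equation).** *Fix $z$ large enough. Then, with constants independent of $\varepsilon$ and $\eta$:*

1. *$\|Z\|_w^2\le C\sqrt N$ for large $N$, and $\sum_x\mathbb EZ^\nabla(x)^2<\infty$.*
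2. *$\limsup_NN^{-1/4}\|\Delta-\eta\,\Xi(\cdot-ke_1)\|_w\le C\varepsilon$.*
3. *If $\lambda\sqrt N\to\infty$, then $\limsup_NN^{-1/4}\|V(0,\cdot)-\Xi\|_w\le C\varepsilon$.*

### 3.3 The chaos expansion

The *rescaled position* of $x$ is $(x_1/N,(x_2-\Lambda'(\lambda)x_1)/\sqrt N)$. Fix $t_0>0$.

**Lemma 3.5.** *The following hold uniformly when $t_0N\le x_1-u_1\le N$.*

1. *The sum of $\mathbb E\,\Xi(u,x)^2$ over $u$ in a given column is at most $C(t_0)N^{-1/2}$, with a constant independent of $\eta$.*
2. *As a function of the rescaled positions, $\sqrt N\,\Xi(u,x)$ is bounded and asymptotically equicontinuous in $L^2$. Its finite-dimensional laws converge to those of $\mathcal Z_{\beta\|\eta\|_2}$.*
3. *If $t_0N\le x_1\le N$ and $x_1/3\le m\le2x_1/3$, then $\sum_{u\in C_m}\Xi(0,u)\Xi(u,x)-\Xi(0,x)=o(N^{-1/2})$ in $L^2$.*
4. *If $\lambda\sqrt N\to\infty$, the sum of $\mathbb E|\Xi(u,x)-\sum_j\varphi(j)\Xi(u-je_2,x)|^2$ over $u$ in a given column is $o(N^{-1/2})$.*

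*Proof.* Fourier inversion shows that $p$ has the semigroup property and that
$$\sum_yp(n,y)^2+\sup_y|p(n,y)|\le Cn^{-1/2}.$$
It also shows that, for $n/N\to t>0$, the rescaled function $\sqrt N\,p(n,\cdot)$ converges to the heat kernel, uniformly and in $L^2$.

The products $\eta(x^1)\cdots\eta(x^j)$ in (3.6) are orthogonal, with norm $\|\eta\|_2^j$. Indeed, if the last sites of two products differ, the later factor is a martingale difference. If they agree, the square of that factor is independent of all the others, and we argue by induction.

Fix the columns of $x^1,\dots,x^j$, and let $n_0,\dots,n_j$ be the time arguments of the factors $p$. Summing the squared coefficients over all vertical coordinates, including that of $u$, gives at most $\prod_iCn_i^{-1/2}$. If $u$ is fixed, we bound the factor with the largest time $n_{i^*}$ in sup norm. This gives at most
$$C(k,t_0)\,(j+1)\,N^{-1}\prod_{i\ne i^*}Cn_i^{-1/2}.$$
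Now sum over the columns, using Dirichlet integrals and $\lambda^2\le CN^{-1/2}$. Apart from the normalization $N^{-1/2}$, respectively $N^{-1}$, the $j$-th term contributes $O(C^j/\Gamma((j+1)/2))$. This proves (1), and reduces the other claims to a fixed $j$.

The same integrals show that configurations with some $n_i/N$ small are negligible. So are those with a site in a prescribed set of $o(N)$ columns. This proves (3), because the difference there consists of the terms with a site in the columns $[m,m+k]$.

On the remaining configurations the kernels converge in $L^2$, which gives (4) and the equicontinuity. Finally, approximate the limiting kernels by sums of products of indicators of rectangles with disjoint time projections. The central limit theorem for the bounded, finitely dependent, orthogonal field $\eta$ then gives convergence to the Wiener chaos series of $\mathcal Z_{\beta\|\eta\|_2}$. ∎

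### 3.4 Conclusion

**The limit in Theorem 1.1.** Take $\lambda=0$, so that $\Xi=p$. By (3.3),
$$\phi_N(0)=\phi_0(0)+\sum_{0\le v_1<N}\Delta(v).$$
The variable $|\ell(X_{\tau^N})-\ell(X_{H_N})|$ is at most a constant times the largest diameter of the first $N+1$ slabs. Hence $\phi_N(0)$ differs from $E_{0,\omega}Y_N-\rho N$ by $O(\log N)$ in $L^2$.

By orthogonality and Theorem 3.4(2), the variable $N^{-1/4}\phi_N(0)$ is asymptotically within $C\varepsilon$ in $L^2$ of
$$N^{-1/4}\sum_{v_1<N}p(v-ke_1)\,\eta(v).$$
This sum is asymptotically normal. Its variance tends to $\|\eta\|_2^2\int_0^1(4\pi\sigma^2t)^{-1/2}dt=\|\eta\|_2^2/(\sigma\sqrt\pi)$. Let $\varepsilon\to0$. ∎

**Proof of Theorem 1.2.** Replacing $N$ by a multiple, we may assume $t\le1$. We claim that
$$\limsup_N\ \sup_{t_0N\le x_1\le N}\sqrt N\ \mathbb E|V(0,x)-\Xi(0,x)|\le C(t_0)\,\varepsilon .\tag{3.7}$$

Put $\epsilon_n=\sum_{u\in C_n}\mathbb E|V(0,u)-\Xi(0,u)|^2$. By Theorem 3.4 and Markov's inequality, there is $m\in[x_1/3,2x_1/3]$ such that
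$$\sum_{u\in C_m}\mathbb EZ(u)^2\le CN^{-1/2},\qquad \epsilon_m+\epsilon_{x_1-m}\le C\varepsilon^2N^{-1/2}.$$
The strong Markov property gives $V(0,x)=\sum_{u\in C_m}Z(u)V(u,x)$. We make three replacements in this sum, each estimated by the Cauchy–Schwarz inequality.

- Replace $V(u,x)$ by $\Xi(u,x)$. By stationarity, $\sum_{u\in C_m}\mathbb E|V(u,x)-\Xi(u,x)|^2=\epsilon_{x_1-m}$, so the cost is $C\varepsilon N^{-1/2}$.
- Replace $Z(u)$ by its average $V(0,u)$. Moving the average onto $\Xi(\cdot,x)$ and using Lemma 3.5(4), the cost is $o(N^{-1/2})$.
- Replace $V(0,u)$ by $\Xi(0,u)$. By Lemma 3.5(1), the cost is $C\varepsilon N^{-1/2}$.

Lemma 3.5(3) now proves (3.7). The theorem follows from Lemma 3.5(2) on letting $\varepsilon\to0$, since $\mathcal Z_b$ is continuous in $b$ in $L^2$. The means converge because $\mathbb E\,\Xi=p$. ∎

**Proof of Corollary 1.3.** Take $N=n$, and choose $\lambda$ with $n\Lambda'(\lambda)=\lceil y_n\rceil$. Then $\lambda\sim u_nn^{-1/4}/\sigma^2$.

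In units of time $\sigma^2/b^4$ and of length $\sigma^2/b^2$, the field $\mathcal Z_b$ becomes $\mathcal S$. Parts 1 and 2 therefore follow from Theorem 1.2.

Amir, Corwin and Quastel [3] proved that
$$\frac{\log\mathcal S(0,0;T,0)+T/24}{(T/2)^{1/3}}\ \Rightarrow\ \text{GUE Tracy–Widom}\qquad(T\to\infty).\tag{3.8}$$
Part 2 holds along every convergent sequence $T_n$, hence locally uniformly in $T$. A diagonal argument gives part 3. ∎

We record a version of Theorem 1.2 for intervals. For $I\subset C_n$, put $W(u,I)=\sum_{x\in I}K(u,x)\mathcal E_\lambda(x-u)$, and extend $W$ linearly to initial laws.

**Lemma 3.6.** *Let $\lambda\sqrt N\to\infty$. Suppose that, after rescaling, intervals $I_N$ converge to $\{t\}\times I$ with $t>0$ and $I$ bounded, and that probabilities $\nu_N$ on $C_0$ converge to $\nu$ and have uniformly bounded supports. Then*
$$W(\nu_N,I_N)\Rightarrow\int\nu(da)\int_I\mathcal Z_{\beta\gamma}(0,a;t,a')\,da'.$$
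*For each fixed site $u$, we also have $W(u,I_N)-W(0,I_N)\to0$ in $L^1$.*

*Proof.* By (3.7), $\mathbb EV(0,x)\le CN^{-1/2}$. So $\mathbb EW(0,J)\le C/(\lambda\sqrt N)\to0$ for every interval $J$ of length $1/\lambda$ in the column of $I_N$. It follows that $W(u,I_N)-\sum_{x\in I_N}V(u,x)\to0$ in $L^1$. By stationarity, (3.7) holds from every starting site. Apply Lemma 3.5(2). ∎

## 4 Proof of Theorem 3.3

### 4.1 Common cuts

Consider two walks started from $0$ and $(0,y)$, independent given the environment. Neither reaches $C_{-1}$ with annealed probability $h(y)=\mathbb E[\mathfrak b(0)\mathfrak b(0,y)]$. This is positive and equals $(\mathbb E\mathfrak b)^2+O(e^{-c|y|})$, so $\inf h>0$.

**Lemma 4.1.** *The first common cut $L^*\ge1$ of the two walks has exponential moments, uniformly in $y$. So do the diameters of their paths to $C_{L^*}$. The same holds for walks in independent environments.*

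*Proof.* We use the restart argument of [17, 8]. Let $j_0=1$. Given $j_i<\infty$, let $j_{i+1}$ be the least $n>j_i$ such that one of the walks steps to the left of $C_{j_i}$ between its first visits to $C_{j_i}$ and $C_n$.

Given the paths to $C_{j_i}$, the law of $j_{i+1}-j_i$ involves only unvisited columns. This increment is infinite with conditional probability at least $\inf h$. It is finite and larger than $s$ with conditional probability at most $2\mathbb P_0(X_{\tau_1}\cdot e_1\ge s)$. Hence the last finite $j_i$, which is a common cut, has an exponential tail. The bound on diameters follows from (3.1). ∎

Let $q_L(y,y')$ be the expected product of weights, summed over the pairs of paths from $0$ and $(0,y)$ to $C_L$ that end at signed vertical distance $y'$ and whose only common cut in $[0,L)$ is $0$. Put $q=\sum_{L\ge1}q_L$.

Splitting at $L^*$ gives $qh=h$. So $q^h(y,y')=q(y,y')h(y')/h(y)$ is a Markov kernel, and it is irreducible by ellipticity.

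The analogous kernel for independent environments is a symmetric aperiodic random walk kernel $\bar q(y'-y)$. Two paths of diameter less than $|y|/2$ are disjoint. Lemma 4.1 therefore gives
$$\sum_{y'}|q(y,y')-\bar q(y'-y)|\,e^{c|y'-y|}\le Ce^{-c|y|},\tag{4.1}$$
and the same bound holds for $q^h$.

### 4.2 A Liouville lemma

**Lemma 4.2.** *Let $\Gamma$ be a positive definite function on $\mathbb Z$ with $\Gamma=\Gamma q$. Then $\Gamma$ has a limit at infinity, and this limit determines $\Gamma$.*

*Proof.* Let $\varsigma$ be the spectral measure of $\Gamma$. By (4.1), the function $g=\Gamma(q-\bar q)$ decays exponentially. Moreover,
$$(1-\hat{\bar q}(\theta))\,\varsigma(d\theta)=\hat g(\theta)\,d\theta/2\pi .$$
So $\varsigma$ is an atom at $0$ plus the density $\hat g/(2\pi(1-\hat{\bar q}))$. This density is meromorphic near the circle and integrable, hence analytic. Thus $\Gamma$ converges exponentially fast to the mass of the atom.

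Two solutions with the same limit differ by a summable solution $\Gamma'$. Then $|\Gamma'|\le|\Gamma'|q$, and summing against $h$ shows that equality holds. If $\Gamma'\ne0$, then $|\Gamma'|h$ is a finite invariant measure for $q^h$, so this chain is positive recurrent.

Take $f(y)=|y|+e^{-\delta|y|}$ with $\delta$ small. For large $|y|$ we have $\bar qf-f\ge c\delta^2e^{-\delta|y|}$, which dominates the error in (4.1). So $f$ is a submartingale for $q^h$ outside some interval $[-R,R]$, and its increments have bounded conditional first moments. If the entrance time into $[-R,R]$ had finite mean, optional stopping would give $f(y)\le R+1$ for all $y$. This is false, so $\Gamma'=0$. ∎

### 4.3 The invariant density

**Step 1: part (1) for $U$.** Let $F$ depend only on $\omega$ in $[-k,k]^2$. Split each path to $x$ at its last cut in $[1,x_1-k]$, if there is one. This gives
$$U(x)=\sum_{1\le u_1\le x_1-k}U(u)\,\mathcal E_\lambda(x-u)\,J_k(u,x)+\text{remainder}.$$
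Here $J_k(u,x)\le1$ is the weight of the paths from $u$ to $x$ with a cut at $u_1$ and none in $(u_1,x_1-k]$. The remainder comes from the paths with no cut in $[1,x_1-k]$.

The variable $J_k(u,x)F(x)$ is independent of $U(u)$. By (3.1), $\mathbb EJ_k(u,x)\le Ce^{-c|x-u|}$ when $|x-u|\ge Ck$. The weights in the remainder obey the same bound, with $u$ the starting site. The inequalities of Minkowski, Hölder and Young give
$$\|UF\|_w\le Ck^2e^{C\lambda k}\,\|F\|_4\,(1+\|U\|_w).$$
Summing over the layers of a quasi-local variable proves the claim.

**Step 2: the limiting covariance.** Suppose $\|U\|_w\to\infty$, and put
$$\Gamma_N(y)=\|U\|_w^{-2}\sum_xw(x_1)\,\mathbb E[U(x)U(x+ye_2)].$$
This function is positive definite, with $\Gamma_N(0)=1$.

Split the two paths at their last common cut. By Lemma 4.1, the pairs with no positive common cut contribute $O(\|U\|_w^{-2})$. For the other pairs, the final portion is independent of the initial one. Its factors $\mathcal E_\lambda$, and the ratio of the weights $w$, tend to one. They are dominated by Lemma 4.1 and (3.4). So every subsequential limit satisfies $\Gamma=\Gamma q$ and $\Gamma(0)=1$.

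For $U=Z$ and $\lambda=0$, Lemma 3.1(2) gives $\sum_{x\in C_n}\mathbb EZ(x)^2\ge cn^{-1/2}$. So this case does have $\|U\|_w\to\infty$, and a nonzero, nonnegative solution exists. By Lemma 4.2, its limit at infinity is nonzero. Let $\Pi$ be its multiple with limit $1$. By irreducibility, $c\le\Pi\le C$. Lemma 4.2 now shows that, whenever $\|U\|_w\to\infty$,
$$\Gamma_N\to\Pi/\Pi(0).\tag{4.2}$$

**Step 3: construction of $\mu$.** Let $\mu_k(x)$ be the total weight of the paths from $C_{x_1-k}$ to $x$ whose starting column is a cut. By stationarity, $\mathbb E\mu_k(0)\ge\mathbb E\mathfrak b>0$.

Define $Q_0=\mathrm{Id}$ and $Q_k=\sum_{L=1}^kQ_{k-L}q_L$. Then $\mathbb E\mu_k(0)^2=\sum_yQ_k(y,0)$. Induction on $k$ gives $\Pi Q_k\le\Pi$, so $\mu_k(0)$ is bounded in $L^2$.

Let $\mu(0)$ be a weak limit point of the Cesàro means of $\mu_k(0)$, normalized to have mean one. The inequality $\mu_{k+1}(x)\le\sum_{u\in C_{x_1-1}}\mu_k(u)K(u,x)$ passes to the limit, because $\sum_u\|K(u,x)\|_2<\infty$. By stationarity, both sides of the limiting inequality have the same mean. This proves (3.5).

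By ergodicity, $\mu$ does not vanish identically on a column. Ellipticity and (3.5) then give $\mu>0$.

**Step 4: conclusion.** Let $m\to-\infty$ in (3.5). By (3.1), the paths without a suitable cut contribute a term tending to zero in $L^1$. Thus $\mu(x)=\sum_u\mu(u)J_k(u,x)$, and Step 1 applies to $\mu$.

In the same way, $\mu(v)\mu(v')$ can be decomposed at the last common cut to the left of any given column. Here the remainder tends to zero in probability: its moment of order $1/2$ does so, by the Cauchy–Schwarz inequality and Lemma 4.1.

It follows that $\mathbb E[\mu(0)\mu(0,y)]$ is a positive definite solution of $\Gamma=\Gamma q$. By mixing it tends to $1$, so it equals $\Pi(y)$.

Finally, given $v,v'$ and $F$, split both paths at their last common cut lying to the left of $v$, $v'$ and the sites on which $F$ depends. Independence gives
$$\mathbb E[\mu(v)\mu(v')F]=\sum_y\Pi(y)A(y),$$
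where $A(y)$ is the expectation of $F$ times the weight of the final portions, summed over starting pairs at distance $y$. By Lemma 4.1, $A$ is summable. The same decomposition for $U$, handled as in Step 2, shows that the left side of part (2) equals $\sum_y\Gamma_N(y)A(y)+o(1)$. Now use (4.2). ∎

## 5 Proof of Theorem 3.4

### 5.1 Fourier decomposition

Let $s=1$ if $U=Z$, and $s=0$ if $U=Z^\nabla$. Put $\mathcal D=1+\|U\|_w^2$. For $|\theta|\le\delta_0$ and $\zeta=\lambda+i\theta$, define
$$m_n(\theta)=\sum_{u\in C_n}U(u)e^{i\theta u_2}\,\mathbb E[\Psi_\zeta(u)\mid\mathcal F_n],\qquad d_\theta(v)=\sum_{u\in C_{v_1}}U(u)e^{i\theta u_2}\,\partial_v\Psi_\zeta(u).$$
Multiplying (3.2) by $r(\theta)^{n+1}$ and iterating, we obtain
$$m_n=r^nm_0+\sum_{0\le v_1<n}r^{n-v_1}d_\theta(v),\qquad \|m_0-s\|_2\le C|\zeta|.\tag{5.1}$$
Lemma 3.2 and Theorem 3.3(1) give
$$\|d_\theta\|_w^2\le C|\zeta|^2\mathcal D,\qquad \|d_\theta-\lambda e^{i\theta v_2}\Delta\|_w^2\le C(\theta^2+\lambda^4)\mathcal D,\tag{5.2}$$
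the second bound being for $U=Z$. For every martingale difference field $G$, orthogonality and (3.4) give
$$\sum_nw(n)\,\mathbb E\Big|\sum_{0\le v_1<n}r^{n-v_1}G(v)\Big|^2\le\frac{C\|G\|_w^2}{z/N+\theta^2}.\tag{5.3}$$
Let $\hat U_n$ be the Fourier transform of $U$ on $C_n$. Expand $\Psi_\zeta$ in powers of $\zeta$, and apply Plancherel's identity and Theorem 3.3(1) to each term. For $\lambda\le\delta\le\delta_0$, this gives
$$\int_{-\delta}^\delta\sum_nw(n)\,\mathbb E|m_n-\hat U_n|^2\,d\theta\le C\delta^2\mathcal D.\tag{5.4}$$
For large $N$, none of these constants depends on $z$.

### 5.2 The second moment bound

Let $\mathsf P_\delta$ be the projection on the vertical frequencies $|\theta|\le\delta$. Combining (5.1)–(5.4) and integrating over $\theta$, we get
$$\|\mathsf P_\delta U\|_w^2\le Cs\sqrt N+C\big(\lambda^2\sqrt{N/z}+\delta\big)\mathcal D.\tag{5.5}$$

Suppose $\mathcal D\to\infty$ along a subsequence. By (4.2), the spectral measures of $\Gamma_N$ converge weakly to a measure with an atom of mass $1/\Pi(0)$ at the origin. Hence
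$$\liminf\|\mathsf P_\delta U\|_w^2/\mathcal D\ge1/\Pi(0).$$
Since $\lambda^2\sqrt N\to\beta^2$, we can take $z$ large and $\delta$ small so that the coefficient of $\mathcal D$ in (5.5) is eventually less than $1/(2\Pi(0))$. It follows that $\mathcal D\le C(1+s\sqrt N)$. For $Z^\nabla$, let $N\to\infty$. This proves part (1).

### 5.3 Replacement of the noise

Put $\bar Z=p+\lambda\,p*\Delta$. By (5.3) and part (1), the part of $\bar Z$ at frequencies $|\theta|\ge R/\sqrt N$ has squared norm at most $C\sqrt N/R$. Comparing $\bar Z$ with (5.1) by means of (5.2)–(5.4) then gives
$$\limsup_NN^{-1/4}\|\mathsf P_\delta Z-\bar Z\|_w\le C\sqrt\delta .$$
Let $A$ be any vertical averaging operator whose multiplier $\hat A$ tends to $1$ uniformly on $|\theta|\le R/\sqrt N$, for each $R$. Then
$$\limsup_NN^{-1/4}\|AZ-\bar Z\|_w\le C\sqrt\delta+C\limsup_N\sup_{\delta\le|\theta|\le\pi}|\hat A(\theta)|.\tag{5.6}$$

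Let $A_L$ be the average over $L$ consecutive sites, with $L$ fixed. By Theorem 3.3(1), the convergence in Theorem 3.3(2) extends to squares of sums with quasi-local coefficients of summable sizes. Together with part (1), this gives
$$\limsup_NN^{-1/4}\|\Delta-\eta\,A_LZ(\cdot-ke_1)\|_w\le C\,\|\Theta(0)-\eta\,A_L\mu(-ke_1)\|_2 .$$
On subsequences where $\|Z\|_w$ stays bounded, the left side is simply zero.

As $L\to\infty$, we have $A_L\mu\to1$ in $L^2$ by the ergodic theorem. Also, the left side of (5.6) with $A=A_L$ tends to zero. Since $\eta$ is bounded, we conclude that
$$\limsup_NN^{-1/4}\|\Delta-\eta\,\bar Z(\cdot-ke_1)\|_w\le C\varepsilon.\tag{5.7}$$

Consider fields $G$ such that $G(x)$ is $\mathcal F_{x_1}$-measurable and vanishes for $x_1<0$. For them, define $\mathcal AG=\lambda\,p*(\eta\,G(\cdot-ke_1))$. The variables $\eta(x)$ and $G(x-ke_1)$ are independent. So (5.3) gives
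$$\|\mathcal AG\|_w^2\le C\lambda^2\sqrt{N/z}\,(\gamma+1)^2\|G\|_w^2\le\tfrac14\|G\|_w^2,$$
provided $z$ was chosen large enough.

We have $\Xi=p+\mathcal A\Xi$. By (5.3) and (5.7), $\bar Z$ solves the same equation up to an error of norm $(C\varepsilon+o(1))N^{1/4}$. Therefore
$$\limsup_NN^{-1/4}\|\bar Z-\Xi\|_w\le C\varepsilon .$$
With (5.7), this proves part (2). For part (3), apply (5.6) to the average with weights $\varphi$. Its multiplier qualifies because $\lambda\sqrt N\to\infty$, and it tends to zero away from $\theta=0$ because $\lambda\to0$. ∎

## 6 End of the proof of Theorem 1.1: when $\gamma$ vanishes

Suppose that the local drift lies in a fixed line. This line is not vertical, because a martingale with bounded increments cannot tend to $+\infty$. So $X\cdot e_2+bX\cdot e_1$ is a quenched martingale for some $b$. By (3.1), optional stopping applies at $H_n$. Thus $E_{0,\omega}Y_n$ is deterministic, and $\gamma=0$.

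For the converse, we first construct a limit of the gradients of $\phi_n$. By (3.3) and Theorems 3.3(1) and 3.4(1), the martingale $\phi_n(e_2)-\phi_n(0)$ is bounded in $L^2$. Moreover,
$$\phi_n(0)-\phi_n(e_1)=\sum_{u\in C_1}K(0,u)\,(\phi_n(u)-\phi_n(e_1)).$$
So all the limits $g(x,e)=\lim_n(\phi_n(x+e)-\phi_n(x))$ exist in $L^1$. The field $g$ is stationary and $\mathbb Eg(0,e_2)=1$. Since $\phi_n$ is harmonic for the quenched walk to the left of $C_n$,
$$\sum_e\omega_0(e)\,g(0,e)=0.\tag{6.1}$$

Now assume $\Theta=0$. Resample $\omega_0$ independently, and let $D_n(x)$ be the resulting change in $\phi_n(x)$. We claim that
$$\sum_{x\in C_0}\mu(x)D_n(x)=0.\tag{6.2}$$
On $C_0$, neither $\mu$ nor $\phi_0$ depends on $\omega_0$. By (3.3), $\phi_n(x)-\phi_0(x)$ is the sum over $0\le v_1<n$ of
$$\Delta^x(v)=\sum_{u\in C_{v_1}}K(x,u)\,\partial_v\psi(u).$$
By (3.5), $\sum_{x\in C_0}\mu(x)\Delta^x(v)=\Theta(v)=0$ in both environments. For fixed $n$, the change in $\Delta^x(v)$ is exponentially small in $|x|+|v|$ in $L^2$, by (3.1) and Lemma 3.2. We may thus interchange the sums, which proves (6.2).

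Let $\mathcal H_n$ be the event that the walk visits the origin before $C_n$. The Markov property gives
$$D_n(x)=P_{x,\omega}(\mathcal H_n)\,D_n(0)+E_{x,\omega}[D_n(X_{H_n});\mathcal H_n^c].\tag{6.3}$$
On $C_n$ we have $\phi_n=\ell+\mathbb E[\psi\mid\mathcal F_n]$, so $\|D_n(u)\|_2\le Ce^{-c|u|}$ there. Insert (6.3) into (6.2) and use (3.5). We obtain
$$\mu(0)\,|D_n(0)|\le\sum_{u\in C_n}\mu(u)\,|D_n(u)|\ \longrightarrow\ 0\quad\text{in }L^1 .$$
Since $\mu>0$, it follows that $D_n(0)\to0$ in probability. By (6.3), the same holds for every $D_n(x)$.

Thus $g$ is unchanged when $\omega_0$ is resampled, and by stationarity when any other site is. So $g$ is deterministic and does not depend on $x$. By (6.1), the local drift is almost surely orthogonal to the vector $(g(0,e_1),1)$. ∎

## 7 Proof of Theorem 1.4

By ellipticity, the two limits in the theorem do not depend on the starting site, so they are almost surely constant. By reflection, we may take $\lambda>0$. Put
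$$\mathfrak a=\frac{\sigma^2}{(\gamma\lambda)^4},\qquad \mathfrak l=\frac{\sigma^2}{(\gamma\lambda)^2},\qquad N=\lfloor\mathfrak aT\rfloor,\qquad f=\frac1{24}.$$
We take $T$ large and then let $\lambda\to0$. In the units $(\mathfrak a,\mathfrak l)$, the limit in Lemma 3.6 is given by $\mathcal S$ on the time interval $[0,T]$. Divide each column into the *cells*
$$I_{n,j}=\{x\in C_n:\ x_2-n\Lambda'(\lambda)\in[j\mathfrak l,(j+1)\mathfrak l)\}.$$
We must show that the lower and upper limits of $n^{-1}\log W(0,C_n)$ are $-(f+o(1))/\mathfrak a$.

Besides (3.8), we use the following facts.

- For $s<t$, the field $\mathcal S(s,a;t,b)$ is continuous and positive. It is translation invariant in law, satisfies the Chapman–Kolmogorov equation, and is independent over disjoint time intervals [2].
- The process $e^{b^2/2T}\mathcal S(0,0;T,b)$ is stationary in $b$ [3]. With the moment bounds of [2] and Kolmogorov's criterion, this gives $\mathbb E\sup_{b\in[j,j+1]}\mathcal S(0,0;1,b)\le Ce^{-cj^2}$.
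- For each $\theta>0$, $T^{-1}\log\mathbb E\,\mathcal S(0,0;T,0)^\theta\to(\theta^3-\theta)/24$ as $T\to\infty$ [11].

### 7.1 Upper bound

Fix $\varepsilon\in(0,f)$, and $\theta\in(0,1)$ with $\theta^2/24<\varepsilon/2$. Let $\mathcal S_T(\nu,j)$ be the mass sent from a law $\nu$ on $[0,1]$ to $[j,j+1]$ in time $T$. We first show that
$$\sup_\nu\sum_j\mathbb E\,\mathcal S_T(\nu,j)^\theta\le e^{-\theta(f-\varepsilon/2)T}\qquad\text{for large }T.\tag{7.1}$$

Put $A_{ij}=\int_i^{i+1}\!\int_j^{j+1}\mathcal S(1,a;T,b)\,db\,da$. Then
$$\mathcal S(0,i;T+1,j)\ge\inf_{a\in[i,i+1]}\mathcal S(0,i;1,a)\cdot A_{ij}\cdot\inf_{b\in[j,j+1]}\mathcal S(T,b;T+1,j).$$
The three factors are independent, and the two infima are positive with fixed laws. Hence
$$\mathbb EA_{ij}^\theta\le C_\theta\,e^{-\theta(i-j)^2/2(T+1)}\,\mathbb E\,\mathcal S(0,0;T+1,0)^\theta .$$
Also $\mathcal S_T(\nu,j)\le\sum_iS_iA_{ij}$, where $S_i=\int\nu(da')\sup_{a\in[i,i+1]}\mathcal S(0,a';1,a)$. The variable $S_i$ is independent of $A_{ij}$ and has mean at most $Ce^{-ci^2}$. Subadditivity of $x\mapsto x^\theta$ now gives (7.1).

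For a law $\nu$ on a cell of $C_m$ and $L\ge0$, let $W^L(\nu,j)$ be the part of $W(\nu,I_{m+N+L,j})$ coming from paths with a cut at $m$ and none in $[m+N,m+N+L)$. We claim that, for $T$ large and then $\lambda$ small,
$$\sup_{m,\nu}\ \sum_{L,j}e^{\theta(f-\varepsilon)T(N+L)/N}\,\mathbb E\,W^L(\nu,j)^\theta\le1.\tag{7.2}$$

By Jensen's inequality and Lemma 3.1, the terms with a given $L$ satisfy $\sum_j\mathbb EW^L(\nu,j)^\theta\le C_\theta\sqrt{T+L}\,e^{-c\theta L}$. So the terms with $L>C'_\theta T$ contribute at most $1/2$ to (7.2), for a suitable constant $C'_\theta$.

For each of the remaining values of $L$, bound $W^L$ by $W$ and let $\lambda\to0$. Lemma 3.6 applies along any weakly convergent sequence of rescaled initial laws. Lemma 3.1 gives uniform integrability and controls the tails in $j$. By (7.1), these terms contribute at most $(C'_\theta T+1)e^{-\theta\varepsilon T/2}+o(1)$. This proves (7.2).

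Now split a path to $C_n$ at its first positive cut $n_0$, and then successively at the first cut $n_{i+1}\ge n_i+N$, as long as $n_i+N\le n$. Here $n$ itself counts as a cut. Record the columns $n_i$ and the cells in which the path enters them. Given these data, the successive pieces depend on disjoint sets of columns.

Use subadditivity of $x\mapsto x^\theta$, and apply (7.2) conditionally to each complete piece. Lemma 3.1 handles the first and last pieces. We obtain
$$\mathbb E\,W(0,C_n)^\theta\le C_\lambda\,n\,e^{-\theta(f-\varepsilon)Tn/N}.$$
By the Borel–Cantelli lemma, $\limsup_nn^{-1}\log W(0,C_n)\le-(f-\varepsilon)T/N$.

### 7.2 Lower bound

Fix $\varepsilon\in(0,1/100)$. Put $L=\lceil\varepsilon T\rceil$ and $I_\pm=I_{N,\pm L}$. By (3.8) and the stationarity in $b$,
$$\mathbb P\big(\mathcal S(0,a;T,b)<e^{-(f+\varepsilon)T}\big)\to0\qquad(T\to\infty),$$
uniformly in $|a-b|\le L+2$. By Fubini's theorem and Markov's inequality, the opposite inequality holds on at least half of any given unit interval in this range, with probability tending to one. Lemma 3.6 then shows that
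$$W(u,I_\pm)\ge e^{-(f+2\varepsilon)T}\tag{7.3}$$
with probability tending to one, uniformly in $u\in I_{0,0}$, as $\lambda\to0$ and then $T\to\infty$.

We next forbid backtracking. Let $\hat W$ and $\hat K$ denote the parts of $W$ and $K$ coming from paths that do not reach $C_{-1}$. Split such a path at its first visit to $C_R$. By Lemma 3.1(3),
$$\hat W(0,I_\pm)\ge\sum_{u\in C_R,\ |u|\le R^2}\hat K(0,u)\,\mathcal E_\lambda(u)\,W(u,I_\pm)-\mathrm{Err},\qquad \mathbb E\,\mathrm{Err}\le CR^2e^{-cR},$$
for fixed $R$ and small $\lambda$. Let $\lambda\to0$, using the last claim of Lemma 3.6, and then let $R\to\infty$. We find that $(\mathfrak b\,W(0,I_\pm)-\hat W(0,I_\pm))_+\to0$ in probability. The same holds from every $u\in I_{0,0}$ by translation.

Finally, discard the paths that leave the strip $|x_2-\Lambda'(\lambda)x_1|\le C_1T\mathfrak l$, and call the remaining weight $\tilde W$. By Lemma 3.1(2), the discarded weight has mean at most $e^{-T}$ for a suitable constant $C_1$.

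Since $\mathfrak b>0$ almost surely, (7.3) holds for $\tilde W$ with $3\varepsilon$ in place of $2\varepsilon$. Markov's inequality extends this to every law $\nu$ on $I_{0,0}$. Thus, for any $\delta>0$, for $T$ large and then $\lambda$ small,
$$\inf_\nu\ \mathbb P\Big(\min_\pm\tilde W(\nu,I_\pm)\ge e^{-(f+4\varepsilon)T}\Big)\ge1-\delta.\tag{7.4}$$

We now explore the cells $I_{iN,jL}$ by increasing $i$, starting from the unit mass at the origin. A reached cell carries an $\mathcal F_{iN}$-measurable law. Call it *open* if the translate of the event in (7.4) holds for this law. In that case both of its successors are reached and receive the normalized outgoing measures. If a cell receives two measures, it keeps the one from the lower predecessor.

Given $\mathcal F_{iN}$, the reached cells in column $iN$ are open with probability at least $1-\delta$. These events have a range of dependence of at most $2C_1/\varepsilon+2$ cells, which does not depend on $T$. By [13], for small $\delta$ the exploration dominates supercritical oriented percolation. So, with positive probability,
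$$\sum_{x\in C_{iN},\ |x|\le C_\lambda i}Z(x)\ge e^{-(f+4\varepsilon)Ti}\qquad\text{for all }i\ge1.$$

For $iN\le n<(i+1)N$, Jensen's inequality, (3.1) and the Borel–Cantelli lemma show that almost surely $W(x,C_n)\ge e^{-o(i)}$, uniformly over these $x$. Hence
$$\liminf_nn^{-1}\log W(0,C_n)\ge-(f+4\varepsilon)T/N$$
with positive probability, and therefore almost surely. Since $T/N\sim1/\mathfrak a=\gamma^4\lambda^4/\sigma^2$ and $\varepsilon$ is arbitrary, the theorem follows. ∎
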